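\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{Tr}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\bH}{\mathbb H}
\newcommand{\bW}{\mathbb W}
\newcommand{\bU}{\mathbb U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\gS}{\mathfrak S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
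\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Gibbs dynamics of local NLS from Bose gases]{Invariant Gibbs Dynamics of Local Nonlinear Schr\"odinger Equations from Two-Dimensional Bose Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the Wick-ordered nonlinear Schr\"odinger equation on the two-dimensional torus, with any defocusing polynomial nonlinearity and with data distributed according to the $P(\Phi)_2$ measure, from the quantum dynamics of a Bose gas at temperature $1/\lambda\to\infty$. The convergence holds in trace norm, for all times, and for every mixture of coherent states that is absolutely continuous with respect to the Gibbs measure. All multi-time correlation functions converge as well. The gas may be dilute. For pair interactions the range can be as short as $\exp(-\lambda^{-1+\eta})$, and for $p$-body interactions it can be a power of $\lambda$ below the interparticle distance. The proof reduces the dynamics to the convergence of a quantum Fisher information and to the essential skew-adjointness of the classical Liouville operator.
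\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a real polynomial $P$ with positive leading coefficient, the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{eq:NLS}
\ii\partial_tu=(-\Delta+1)u+\wick{P'(|u|^2)u},\qquad x\in\bT^2,
\end{equation}
formally preserves the $P(\Phi)_2$ measure
\[
\dd\mu(u)=z^{-1}\exp\Big(-\int_{\bT^2}\wick{P(|u|^2)}\dd x\Big)\dd\mu_0(u).
\]
Here $\mu_0$ is the Gaussian free field and the colons denote Wick ordering. Samples of $\mu$ are distributions outside $L^2$, where deterministic well-posedness theory does not apply. An invariant flow was constructed by Bourgain \cite{Bou} for the cubic equation, and by Deng, Nahmod and Yue \cite{DNY} for all odd powers.

The measure $\mu$ describes a Bose gas in its high-temperature mean-field regime. The question addressed here is whether \eqref{eq:NLS} describes the motion of that gas. If $\Gamma_\lambda=Z_\lambda^{-1}e^{-\bH_\lambda}$ is the Gibbs state and $S_t$ is the flow of \eqref{eq:NLS}, one expects for instance that
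\[
\lambda\tr\big(e^{\ii t\bH_\lambda/\lambda}a^\dagger(\phi)e^{-\ii t\bH_\lambda/\lambda}a(\psi)\,\Gamma_\lambda\big)
\longrightarrow\int\langle S_tu,\phi\rangle\langle\psi,u\rangle\dd\mu(u)
\]
when the inverse temperature $\lambda$ and the interaction range $\eps$ tend to zero together. We prove this, along with a trace-norm statement that also applies out of equilibrium; see Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

The static problem goes back to Lewin, Nam and Rougerie \cite{LNR15}. Nonlocal measures in dimensions two and three were derived in \cite{LNR21,FKSS22}, and by Liang \cite{Lia1} for three-body interactions. The local $\Phi^4_2$ measure was derived in \cite{FKSS23} for slowly shrinking $\eps$, in \cite{NZZ25,JR} for $\eps=\lambda^\eta$ with small $\eta$, and in \cite{Lia2} for all $\eta<1/2$. The value $\eta=1/2$ is the diluteness threshold, and passing it is posed as an open problem in \cite{JR}. Nam, Yang and Zhu \cite{NYZ} obtained general $P(\Phi)_2$ measures for small $\eta$.

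For the dynamics, Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS19} treated the cubic equation in dimension one, where no renormalization is needed. Nam, Zhu and Zhu \cite{NZZ26} recently treated the renormalized Hartree equation, whose interaction is nonlocal, in dimensions two and three. We know of no earlier derivation of a local Gibbs dynamics in dimension two, at any interaction range.

\subsection{Motivation and the Liouville formulation}

Following a single coherent state under the many-body evolution would require stability estimates for a very rough solution, uniformly in two singular parameters. We compare generators instead. The quantum and classical evolutions are unitary groups on Hilbert spaces built from their equilibrium states. By the Trotter--Kato principle, it is enough to show that the generators converge on a core of the classical generator. This splits the problem in two.

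On the quantum side we use the Duhamel inner product, as in \cite{DLS}. In that norm the time derivative of a Weyl operator is measured exactly by an equilibrium expectation of a double commutator, which is a Fisher information. Hence only static estimates are needed. For these we use the upper-symbol method of \cite{Lia1}, Nelson's argument, and a version of Dyson's lemma that spends only high-momentum kinetic energy, an idea taken from \cite{LSS,Sei}.

On the classical side we show that cylinder functions form a core. The Liouville equation has been used before to construct solutions with Gibbs data \cite{AFS}; what we need is uniqueness for it. The proof uses the invariance of the truncated measures, as in \cite{Bou}, and a random matrix bound of the kind introduced in \cite{DNY2}. It does not use the local theory of \cite{Bou,DNY}.

\subsection{Organization of the paper}

Section~\ref{sec:setting} defines the models and states the results, and Section~\ref{sec:strategy} outlines the argument. The classical uniqueness theorem is proved in Section~\ref{sec:classical} and the equilibrium estimates in Section~\ref{sec:quantum}. Sections~\ref{sec:dynamics} and~\ref{sec:correlations} combine them. The appendix contains the random matrix bound.

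\section{Setting and main results}\label{sec:setting}

We fix $P(s)=\sum_{k=0}^p\beta_ks^k$ with $p\geq2$, real $\beta_k$ and $\beta_p>0$. The constants $c,C>0$ do not depend on $\lambda$, $\eps$ or the cutoff $K$. We take $\lambda$ small and write $\ell=\log(1/\lambda)$. Schatten classes are denoted by $\gS^q$.

\subsection{Many-body framework}

Let $\bT^2=(\R/2\pi\Z)^2$ and $h=-\Delta+1$, with normalized eigenfunctions $e_n$ and eigenvalues $h(n)=|n|^2+1$. Let $\mathfrak D$ be the linear span of the $e_n$. On the bosonic Fock space over $L^2(\bT^2)$ we use the usual operators $a_x$, $a^\dagger_x$, $\dG(\cdot)$ and $\cN=\dG(1)$, and the coherent vectors $\xi(v)=e^{a^\dagger(v)-a(v)}|0\rangle$. For $\phi\in\mathfrak D$ put
\[
\Phi_x=\sqrt\lambda\,a_x,\qquad X_\phi=\sqrt\lambda\,\big(a(\phi)+a^\dagger(\phi)\big),\qquad B_\phi=e^{\ii X_\phi}.
\]
The Weyl operators $B_\phi$ satisfy
\begin{equation}\label{eq:Weyl}
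B_\phi^\dagger\Phi_xB_\phi=\Phi_x+\ii\lambda\phi(x),\qquad
B_\phi B_{\phi'}=e^{-\ii\lambda\Im\langle\phi,\phi'\rangle}B_{\phi+\phi'}.
\end{equation}

\subsection{Classical Gibbs measures and dynamics}

Let $\mu_0$ be the law on $H^{-1}(\bT^2)$ of $u=\sum_nh(n)^{-1/2}g_ne_n$, where the $g_n$ are independent standard complex Gaussians. Let $\Pi_K$ project onto $|n|\leq K$, and set $\cD_K[u]=\int\wick{P(|\Pi_Ku|^2)}\dd x$. We use Nelson's estimates \cite{Sim,OT}: $\cD_K$ has a limit $\cD$, and for $2\leq q<\infty$
\begin{equation}\label{eq:Nelson}
\|\cD-\cD_K\|_{L^q(\mu_0)}\leq Cq^pK^{-1/2},\qquad \sup_K\|e^{-\cD_K}\|_{L^q(\mu_0)}<\infty,
\end{equation}
locally uniformly in the coefficients of $P$. Define the probability measures $\dd\mu=z^{-1}e^{-\cD}\dd\mu_0$ and $\dd\mu_K=z_K^{-1}e^{-\cD_K}\dd\mu_0$. The truncated equation
\[
\ii\partial_tu=hu+N_K(u),\qquad N_K=\partial\cD_K/\partial\bar u,
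\]
has a global flow $S^K_t$ on the range of $\Pi_K$, which preserves the marginal of $\mu_K$. We write $S^K_tu$ for $S_t^K\Pi_Ku$.

Let $\cT$ be the span of the functions $E_\phi(u)=e^{2\ii\Re\langle\phi,u\rangle}$, $\phi\in\mathfrak D$. It is dense in $L^2(\mu)$. Write $\partial_\psi$ for the real directional derivative along $\psi\in\mathfrak D$. The energy $\cE=\langle u,hu\rangle+\cD$ is infinite, but $\partial_\psi\cE=2\Re\langle h\psi,u\rangle+\partial_\psi\cD$ lies in every $L^q(\mu)$, $q<\infty$. The Liouville operator, which differentiates along \eqref{eq:NLS}, is given on $\cT$ by
\[
\cL E_\phi=\ii\,(\partial_{\ii\phi}\cE)\,E_\phi .
\]

\begin{theorem}[Uniqueness of the Gibbs dynamics]\label{thm:classical}
The operator $\cL$ is essentially skew-adjoint on $\cT\subset L^2(\mu)$. For each $t$, $S^K_tu$ converges in $H^{-1}$, in $\mu$-probability, to a limit $S_tu$. The maps $S_t$ preserve $\mu$, and $e^{t\overline\cL}F=F\circ S_t$ for $F\in L^2(\mu)$.
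\end{theorem}

In particular $S_{t+s}=S_tS_s$ almost everywhere, and $S_tu$ satisfies the time-integrated form of \eqref{eq:NLS} when tested against $\mathfrak D$. For pure powers, the flows of \cite{Bou,DNY} are limits of the same truncations. They therefore agree with $S_t$, up to normalizations and the phase $e^{-\ii t}$.

\subsection{Free Gibbs states and upper symbols}

Put $u_\lambda=m_\lambda u$ with $m_\lambda=(\lambda h/(e^{\lambda h}-1))^{1/2}$. The covariance kernel $G_\lambda$ of $u_\lambda$ under $\mu_0$ satisfies $|G_\lambda|\leq C\ell$ and $|\nabla G_\lambda|\leq C\lambda^{-1/2}$. With $\xi_u=\xi(u_\lambda/\sqrt\lambda)$, the free Gibbs state is
\begin{equation}\label{eq:free}
\Gamma_0=Z_0^{-1}e^{-\lambda\dG(h)}=\int|\xi_u\rangle\langle\xi_u|\dd\mu_0(u);
\end{equation}
see \cite[Lemma~6.2]{Lia1}. For $f\in L^1(\mu)$ define
\[
Q_\lambda(f)=\int f(u)\,|\xi_u\rangle\langle\xi_u|\dd\mu(u),\qquad\text{so that}\quad\|Q_\lambda(f)\|_{\gS^1}\leq\|f\|_{L^1(\mu)}.
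\]

\subsection{Renormalized interaction and Gibbs states}

For $2\leq j\leq p$ let $v_j:(\R^2)^j\to[0,\infty)$ be bounded, measurable, symmetric and translation invariant. We assume that $v_j$ vanishes when two of its arguments are more than distance $1$ apart, that $\int v_j(0,x_2,\dots,x_j)\dd x_2\cdots\dd x_j=1$, and that $v_p\geq c>0$ near the diagonal. No condition is placed on Fourier transforms. Put $v_j^\eps=\eps^{-2(j-1)}v_j(\cdot/\eps)$ and $v^\eps_1=1$, and define
\[
\bU_j=\int v_j^\eps\,\Phi_{x_1}^\dagger\cdots\Phi_{x_j}^\dagger\Phi_{x_j}\cdots\Phi_{x_1}\dd x,\qquad
U_j[u]=\int v_j^\eps\,|u(x_1)|^2\cdots|u(x_j)|^2\dd x,
\]
with $\bU_0=U_0=|\bT^2|$. Thus $\bU_j$ multiplies by $\lambda^j\sum v_j^\eps(x_{i_1},\dots,x_{i_j})$, summed over distinct particles. For constant $\zeta\in\mathbb C$, Wick's theorem gives
\[
\int U_j[\zeta+u_\lambda]\dd\mu_0(u)=|\bT^2|\sum_{k\leq j}\kappa_{jk}|\zeta|^{2k},\qquad\kappa_{jj}=1,\quad|\kappa_{jk}|\leq C\ell^{j-k}.
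\]
The triangular system $\sum_jc_j\kappa_{jk}=\beta_k$ determines coupling constants with $c_p=\beta_p$ and $|c_j|\leq C\ell^{p-j}$. We set
\[
\bW_\lambda=\sum_{j=0}^pc_j\bU_j,\qquad\bH_\lambda=\lambda\dG(h)+\bW_\lambda,\qquad\Gamma_\lambda=Z_\lambda^{-1}e^{-\bH_\lambda}.
\]
For $p=2$ this is the usual Bose gas with a repulsive pair potential, and the only counterterms are the chemical potential and a constant. We write $\langle A\rangle=\tr(A\Gamma_\lambda)$ and $A(t)=e^{\ii t\bH_\lambda/\lambda}Ae^{-\ii t\bH_\lambda/\lambda}$.

\subsection{Main results}

The number $\eta_p>1/2$ below depends only on $p$ and is fixed in Section~\ref{sec:quantum}.

\begin{assumption}\label{ass}
For some fixed $\eta\in(0,1/2)$, the range $\eps=\eps(\lambda)$ satisfies
\[
\exp(-\lambda^{-1+\eta})\leq\eps\leq\lambda^\eta\quad\text{if }p=2,\qquad\qquad
\lambda^{\eta_p}\leq\eps\leq\lambda^\eta\quad\text{if }p\geq3.
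\]
\end{assumption}

\begin{theorem}[Quantum-to-classical limit of the dynamics]\label{thm:main}
Under Assumption~\ref{ass}, as $\lambda\downarrow0$,
\begin{equation}\label{eq:static}
Z_\lambda/Z_0\to z,\qquad\|\Gamma_\lambda-Q_\lambda(1)\|_{\gS^1}\to0 .
\end{equation}
Moreover, for every $f\in L^1(\mu)$ and $T<\infty$,
\begin{equation}\label{eq:main}
\sup_{|t|\leq T}\big\|e^{-\ii t\bH_\lambda/\lambda}Q_\lambda(f)e^{\ii t\bH_\lambda/\lambda}-Q_\lambda(f\circ S_{-t})\big\|_{\gS^1}\longrightarrow0 .
\end{equation}
\end{theorem}

\begin{corollary}[Multi-time correlations]\label{cor:main}
For $\phi_1,\dots,\phi_k\in\mathfrak D$, $t_1,\dots,t_k\in\R$ and $f\in L^1(\mu)$,
\begin{align}
\tr\big(B_{\phi_1}(t_1)\cdots B_{\phi_k}(t_k)Q_\lambda(f)\big)&\longrightarrow\int\prod_jE_{\phi_j}(S_{t_j}u)\,f(u)\dd\mu(u),\label{eq:cor1}\\
\big\langle X_{\phi_1}(t_1)\cdots X_{\phi_k}(t_k)\big\rangle&\longrightarrow\int\prod_j2\Re\langle\phi_j,S_{t_j}u\rangle\dd\mu(u).\label{eq:cor2}
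\end{align}
\end{corollary}

By linearity, \eqref{eq:cor2} covers every product of creation and annihilation operators, in any order.

\begin{remark}
The choice $f=\mathrm d\mu_0/\mathrm d\mu$ gives $Q_\lambda(f)=\Gamma_0$. So \eqref{eq:main} also describes an ideal Bose gas after the interaction is suddenly switched on.
\end{remark}

\begin{remark}[On the interaction range]
The density is of order $\ell/\lambda$, so the gas is dilute when $\eps=\lambda^{\eta'}$ with $\eta'>1/2$. Assumption~\ref{ass} includes such ranges for every $p$, and all of them for $p=2$. When $\log(1/\eps)$ is of order $1/\lambda$, two-body scattering is expected to change the effective coupling. We do not treat that regime or hard cores, and we obtain no rate in \eqref{eq:main}.
\end{remark}

\section{Strategy of the proof}\label{sec:strategy}

\noindent\textbf{The classical core.} We use $F\circ S_t^K$ as an approximate solution of $\partial_tG=\cL G$. The error is its gradient paired with the part of the nonlinearity that involves modes above $K$. Conditionally on the low modes, that pairing has size $K^{-1}$ times the $L^2$-norm of the gradient, up to logarithms. It therefore suffices to bound the linearized flow by $K^{1/2}$ for short times. Gronwall's inequality alone gives a growth rate $(\log K)^C$, which is too large. Averaging the linearized operator over a short time lowers the rate to $O(\log K)$.

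\smallskip
\noindent\textbf{The Gibbs state.} We show that $\Gamma_\lambda$ is within $\lambda^\delta$ of $Q_\lambda(1)$ in trace norm. All counterterms are powers of $\ell$, so this rate allows us to compute the double commutator in the explicit state $Q_\lambda(1)$.

\smallskip
\noindent\textbf{The generators.} The Weyl relations give weak convergence of $(\ii/\lambda)[\bH_\lambda,B_\phi]$ to $\cL E_\phi$. The double commutator gives convergence of the norms. Together they give strong convergence.

\section{Classical model: uniqueness of the Gibbs dynamics}\label{sec:classical}

In this section $K$ is large, $L=\log K$, and gradients and operator norms refer to $L^2(\bT^2)$. Gaussian integration by parts and \eqref{eq:Nelson} give $\int\partial_\psi G\dd\mu=\int G\,\partial_\psi\cE\dd\mu$ for $G\in\cT$ and for $G=\partial_\psi\cE$. Therefore
\begin{equation}\label{eq:IBP}
\|\cL E_\phi\|_{L^2(\mu)}^2=\int\partial^2_{\ii\phi}\cE\dd\mu,\qquad
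\langle E_{\phi'},\cL E_\phi\rangle_{L^2(\mu)}=-2\Im\langle\phi',\phi\rangle\int E_{\phi-\phi'}\dd\mu .
\end{equation}
The second identity shows that $\cL$ is skew-symmetric. Every compactly supported Lipschitz function of $\Pi_Ku$ lies in the domain of $\overline\cL$, which acts on it as the derivative along the vector field of \eqref{eq:NLS}. To see this, mollify, periodize with a large period, and take Fej\'er means; the gradients converge boundedly almost everywhere. We write $\cL_K$ for the derivative along the flow $S^K_t$.

\subsection{The linearized flow}

\begin{lemma}[Growth of tangent vectors]\label{lem:tangent}
There are locally Lipschitz functions $\fa,\fb\geq0$ on the range of $\Pi_K$ with the following properties.
\begin{enumerate}
\item[(i)] $\|\fa\|_{L^4(\mu_K)}\leq CL$ and $\mu_K(\fb>1/2)\leq e^{-L^2}$.
\item[(ii)] On $\{\fb\leq3\}$ one has $\|u\|_{L^\infty}\leq L^C$, $|\nabla\fa|\leq L^C$ and $|\nabla\fb|\leq K^C$.
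\item[(iii)] If $T\leq1$ and $\fb(S_s^Ku)\leq2$ for $0\leq s\leq T$, then
\[
\sup_{0\leq t\leq T}\|DS_t^K(u)\|\leq C\exp\Big(\int_0^T\fa(S^K_su)\dd s\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:Nelson}, it suffices to prove the probabilistic bounds under $\mu_0$, with the exponent $4$ replaced by $8$ and a slightly smaller probability.

\emph{Step 1: time averaging.} Let $P_K(\zeta)=\wick{P(|\zeta|^2)}$, ordered with the variance of $\Pi_Ku(x)$. Its coefficients are $O(L^p)$. The linearized equation is $\partial_t\psi=-\ii h\psi+M(u)\psi$, where
\[
M(u)\psi=-\ii\,\Pi_K\big(\partial_\zeta\partial_{\bar\zeta}P_K(u)\,\psi+\partial_{\bar\zeta}^2P_K(u)\,\bar\psi\big).
\]
Set
\[
\fb_0(u)=L^{-3p-1}\sup_{s\in\R}\big(\|e^{-\ii sh}u\|_{L^\infty}+\|e^{-\ii sh}N_K(u)\|_{L^\infty}\big).
\]
At each $(s,x)$ the two functions inside the norms are Gaussian polynomials of degree at most $2p$, with variance $O(L^{2p})$. They are trigonometric polynomials in $(s,x)$ of degree $O(K^2)$. Hypercontractivity and Bernstein's inequality give $\|\fb_0\|_{L^q(\mu_0)}\leq C/L$ for $q=L^2$.

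Suppose that $\fb_0\leq2$ along the trajectory during $[0,\tau]$. Duhamel's formula gives $\|S_s^Ku-e^{-\ii sh}u\|_{L^\infty}\leq2\tau L^{3p+1}$ there. Expanding the linearized flow to first order, we find $C_1=C_1(p)$ such that $\|M\|\leq L^{C_1}$ along the trajectory and, if $\tau L^{C_1}\leq1$,
\begin{equation}\label{eq:step}
e^{\ii\tau h}DS^K_\tau(u)=1+\tau\overline M(u)+O(\tau^2L^{C_1}),\qquad
\overline M(u)=\frac1\tau\int_0^\tau e^{\ii sh}M(e^{-\ii sh}u)e^{-\ii sh}\dd s .
\end{equation}
We fix $\tau=L^{-C_1}$.

\emph{Step 2: the entries of $\overline M$.} The linear and antilinear parts of $\overline M$ are sums of boundedly many matrices. Up to a constant, the $(k,k')$ entry of each is
\[
\sum_{n_1,\dots,n_m}\omega(\tau\Omega)\,\frac{\wick{g_{n_1}^{\iota_1}\cdots g_{n_m}^{\iota_m}}}{\sqrt{h(n_1)\cdots h(n_m)}},
\qquad\Omega=\iota h(k)+\iota'h(k')+\sum_j\iota_jh(n_j).
\]
Here $m\leq2p-2$ is even, the $\iota$'s are fixed signs, $g^+=g$, $g^-=\bar g$, and $|\omega(x)|\leq C/(1+|x|)$. All frequencies are at most $K$, and the sum is restricted by $\iota k+\iota'k'+\sum_j\iota_jn_j=0$.

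Let $R=L^{C_2}$, with $C_2$ chosen below. Call $n_j$ \emph{high} if $|n_j|>R$. Say that $n_j$ is \emph{paired with $k$} if $n_j=k$ and $\iota_j=-\iota$, and similarly for $k'$. Write $\overline M=M_0+M_1+M_2$, where
\begin{itemize}
\item $M_0$ contains the terms with no high frequency;
\item $M_2$ contains the terms in which some high frequency is paired with neither $k$ nor $k'$, or two high frequencies coincide;
\item $M_1$ contains the rest. These have one high frequency paired with $k$, or one paired with $k'$, or one of each, and no other.
\end{itemize}

\emph{Step 3: the nonresonant part $M_2$.} Split $M_2$ into $O(L^m)$ pieces, by fixing dyadic sizes $h(n_j)\sim N_j^2$ and the first frequency or pair of frequencies that places the term in $M_2$. We apply Lemma~\ref{lem:chaos} to each piece. Fix $I\subset\{1,\dots,m\}$ and consider the coefficient matrix with rows $(k,n_I)$ and columns $(k',n_{I^c})$. Its entries are $O(\prod_jN_j^{-1})$. A row has $O(\prod_{I^c}N_j^2)$ nonzero entries and a column has $O(\prod_IN_j^2)$. So Schur's test bounds its squared norm by $C$, and we improve one of the two counts.

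If two high frequencies coincide, one count drops by a factor $cR^2$. Suppose instead that $n_i$ is high and unpaired, say with $i\in I^c$. Fix $k$ and all $n_j$, $j\neq i$, so that $k'$ is determined by $n_i$. If $\iota_i=\iota'$, the level sets of $n_i\mapsto\Omega$ are circles. If $\iota_i=-\iota'$, then $d=k'-n_i$ is fixed and nonzero, and $\Omega=\pm2d\cdot n_i+\text{const}$, so the level sets are lines. Either way, each integer value of $\Omega$ is taken by $O(N_i)$ choices of $n_i$. Hence
\[
\sum_{n_i}|\omega(\tau\Omega)|\leq CN_iL/\tau\leq CN_i^2\,\frac{L}{\tau R}.
\]
The case $i\in I$ is the same with rows and columns exchanged. For $q=L^2$ we obtain
\[
\big\|\,\|M_2\|\,\big\|_{L^q(\mu_0)}\leq CL^{4p}\big(L/(\tau R)\big)^{1/2}\leq1/L
\]
once $C_2$ is large. We put $\fb=\fb_0+\|M_2\|$. Markov's inequality gives the bound on $\fb$ in (i).

\emph{Step 4: the resonant parts.} The norm of $M_0$ is at most a time average of sup norms of Wick polynomials in $\Pi_Re^{-\ii sh}u$. So $\|M_0\|$ has $L^8$-norm at most $C(\log R)^C\leq CL$.

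For $M_1$ we use the Hilbert--Schmidt norm. Its second moment is at most $C\sum\prod_jh(n_j)^{-1}$, summed over all admissible $(k,k',n)$. Terms with one high frequency contribute $CL(\log R)^{m-1}$. In terms with two high frequencies the remaining frequencies satisfy $\sum\iota_jn_j=0$, so their sum is bounded, and these terms contribute $CL^2$. By hypercontractivity, $\fa=\|M_0\|+\|M_1\|_{\gS^2}$ satisfies (i).

For fixed low frequencies, a term of $M_1$ is a Wick monomial in those low modes times a matrix. That matrix is either one row or column with entries $\hat u(k')^{\pm}$ or $\hat u(k)^{\pm}$, or has entries $\hat u(k)^\pm\hat u(k')^\pm$, in each case times bounded deterministic factors. There are $R^C=L^C$ choices of low frequencies, in $M_0$ as well. So $|\nabla\fa|\leq L^C$ when $\|u\|_{L^2}\leq L^C$. The other bounds in (ii) are immediate.

\emph{Step 5: iteration.} Under the hypothesis of (iii), \eqref{eq:step} bounds the linearized flow over $[s,s+\tau]$ by $\exp(\tau\fa(S^K_su)+C\tau)$. Cut $[0,t]$ along a grid of mesh $\tau$. Choose its offset so that $\tau$ times the sum of $\fa$ over the grid is at most $\int_0^T\fa(S_s^Ku)\dd s$. The two incomplete intervals each contribute a factor at most $e$.
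\end{proof}

\subsection{Approximate solutions of the Liouville equation}

\begin{lemma}\label{lem:approx}
Let $F\in\cT$ with $\|F\|_\infty\leq1$, and let $0<T\leq1$. There are compactly supported Lipschitz functions $G_t$ of $\Pi_Ku$, continuously differentiable in $t\in[0,T]$, such that $|G_t|\leq1$ and
\[
\limsup_{K\to\infty}\|G_0-F\|_{L^2(\mu)}\leq CT^2,\qquad
\limsup_{K\to\infty}\sup_{t\leq T}\|(\overline\cL-\partial_t)G_t\|_{L^2(\mu)}\leq CT .
\]
The constant $C$ is independent of $F$ and $T$.
\end{lemma}

\begin{proof}
Take a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
\[
\fb^*=\sup_{0\leq s\leq T}\fb\circ S_s^K,\quad
\fa^*=\frac4L\int_0^T\fa\circ S_s^K\dd s,\quad
\Theta=\chi(\fb^*)\chi(\fa^*),\quad G_t=\Theta\cdot F\circ S_t^K .
\]
By Lemma~\ref{lem:tangent}(ii), $\fb$ needs a time at least $K^{-C}$ to move from $1/2$ to $1$ along the flow. A union bound over a fine time grid and the invariance of $\mu_K$ give
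\begin{equation}\label{eq:bad}
\mu_K(\fb^*>1)\leq K^Ce^{-L^2},\qquad\mu_K(\fa^*>1)\leq\|\fa^*\|_{L^4(\mu_K)}^4\leq CT^4 .
\end{equation}
Where $\Theta\neq0$, Lemma~\ref{lem:tangent}(iii) gives $\|DS^K_s\|\leq CK^{1/2}$ for $s\leq T$. Thus, almost everywhere,
\begin{equation}\label{eq:grad}
|\nabla G_t|\leq C_FL^CK^{1/2}+K^C\mathbf 1_{\{\fb^*>1\}}.
\end{equation}

By \eqref{eq:Nelson}, the event $|\cD-\cD_K|>1$ has probability at most $e^{-K^c}$. Off this event, $\mathrm d\mu/\mathrm d\mu_K\leq C$. The functions estimated below have $L^8(\mu_0)$-norm at most $K^C$, so it suffices to bound them in $L^2(\mu_K)$. The claim about $G_0$ now follows from \eqref{eq:bad}.

Next,
\[
(\overline\cL-\partial_t)G_t=(F\circ S_t^K)\,\cL_K\Theta+(\overline\cL-\cL_K)G_t .
\]
We have $\cL_K\fa^*=4L^{-1}(\fa\circ S_T^K-\fa)$, which is bounded in $L^4(\mu_K)$. The derivative of $\chi(\fb^*)$ contributes at most $K^C\mathbf 1_{\{\fb^*>1\}}$ to $\cL_K\Theta$. By H\"older's inequality and \eqref{eq:bad}, $\|\cL_K\Theta\|_{L^2(\mu_K)}\leq CT+o(1)$.

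The last term is the derivative of $G_t$ along $-\ii\mathcal R$, where $\mathcal R=\Pi_K\,\partial(\cD-\cD_K)/\partial\bar u$. Put $u_>=u-\Pi_Ku$. The binomial formula for Wick products gives
\[
\mathcal R=\Pi_K\sum_{1\leq i+j\leq2p-1}f_{ij}(\Pi_Ku)\,\wick{u_>^i\,\bar u_>^j},
\]
where $|f_{ij}(\Pi_Ku)|\leq L^C$ pointwise on the support of $\Theta$. Under $\mu_K$, the field $u_>$ is Gaussian and independent of $\Pi_Ku$. Let $G_>$ be its covariance kernel. Convolution with $G_>^m$ has norm at most $CK^{-2}$ on $L^2$ for each fixed $m\geq1$. This is clear for $m=1$, and for $m\geq2$ the Hausdorff--Young inequality gives $\|G_>\|_{L^m}^m\leq CK^{-2}$. So if $\psi$ depends only on $\Pi_Ku$, then on the support of $\Theta$
\[
\mathbb E\big[|\langle\psi,\mathcal R\rangle|^2\,\big|\,\Pi_Ku\big]\leq L^CK^{-2}\|\psi\|_{L^2}^2 .
\]
We apply this to the gradients of $\Re G_t$ and $\Im G_t$. By \eqref{eq:bad} and \eqref{eq:grad},
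\[
\|(\overline\cL-\cL_K)G_t\|_{L^2(\mu_K)}\leq C_FL^CK^{-1/2}\to0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
Suppose that $g\in L^2(\mu)$ satisfies $\langle g,\overline\cL G\rangle=\langle g,G\rangle$ for all $G$ in the domain. With $G_t$ from Lemma~\ref{lem:approx}, the function $y(t)=\langle g,G_t\rangle$ satisfies $|y'-y|\leq CT\|g\|_{L^2}+o(1)$ and $|y|\leq\|g\|_{L^1}$. Letting $K\to\infty$ gives
\[
e^T|\langle g,F\rangle|\leq\|g\|_{L^1}+CT^2\|g\|_{L^2}.
\]
The supremum of $|\langle g,F\rangle|$ over $F\in\cT$ with $\|F\|_\infty\leq1$ is $\|g\|_{L^1}$. Hence $T\|g\|_{L^1}\leq CT^2\|g\|_{L^2}$ for every small $T$, and $g=0$. The map $u\mapsto\bar u$ preserves $\mu$ and $\cT$ and turns $\cL$ into $-\cL$. So both deficiency spaces vanish, and $\overline\cL$ is skew-adjoint.

We record a consequence. Given $F\in L^2(\mu)$, $T<\infty$ and $\epsilon>0$, there is a continuous, piecewise linear curve $F_s$ in a finite-dimensional subspace of $\cT$ such that
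\begin{equation}\label{eq:curve}
\sup_{|s|\leq T}\|F_s-e^{s\overline\cL}F\|_{L^2(\mu)}\leq\epsilon,\qquad\int_{-T}^T\|\partial_sF_s-\cL F_s\|_{L^2(\mu)}\dd s\leq\epsilon .
\end{equation}
Indeed, approximate $F$ by an element of the domain of $\overline\cL{}^2$, whose orbit is $C^1$ in the graph norm. Interpolate this orbit linearly on a fine grid, and approximate the finitely many nodes by elements of $\cT$ in the graph norm.

Differentiating $s\mapsto F_s\circ S^K_{t-s}$ and using the invariance of $\mu_K$, we get
\[
\|F_0\circ S_t^K-F_t\|_{L^2(\mu_K)}\leq\int_{-T}^T\|\partial_sF_s-\cL_KF_s\|_{L^2(\mu_K)}\dd s\leq\epsilon+o(1).
\]
It follows that $F\circ S_t^K\to e^{t\overline\cL}F$ in $\mu$-probability for $F\in\cT$. By invariance, the variables $S_t^Ku$ are bounded in probability in $H^{-1/2}$. Taking $F=E_\phi$ for all $\phi$, we conclude that they converge in probability in $H^{-1}$, to a limit $S_tu$ with $e^{t\overline\cL}F=F\circ S_t$ on $\cT$. Since $\cL1=0$, we have $\int F\circ S_t\dd\mu=\int F\dd\mu$ on $\cT$. So $S_t$ preserves $\mu$, and the identity extends to $L^2(\mu)$.
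\end{proof}

\section{Quantum model: properties of the Gibbs states}\label{sec:quantum}

Partition $\bT^2$ into congruent squares $\Delta$ of side comparable to $\eps$, small enough that $v^\eps_p\geq c\eps^{-2(p-1)}$ on $\Delta^p$. Let $n_\Delta$ be the number of particles in $\Delta$ and put $\nu_\Delta=\lambda n_\Delta/\eps^2$. Counting tuples gives
\[
\bU_j\leq C\eps^2\sum_\Delta\nu_\Delta^j,\qquad\bU_p\geq c\eps^2\sum_\Delta\nu_\Delta^p-C(\lambda/\eps^2)^p .
\]
By Young's inequality,
\begin{equation}\label{eq:stab}
\bW_\lambda\geq c\eps^2\sum_\Delta\nu_\Delta^p-\Lambda,\qquad\Lambda=C(\ell+\lambda/\eps^2)^p .
\end{equation}
In particular $\Gamma_\lambda$ is well defined and has finite energy. The form domain of $\bH_\lambda$ is that of $\dG(h)+\cN^p$, which is preserved by each $B_\phi$.

It is enough to consider sequences $\lambda\to0$ that stay in one of three regimes:
\[
\text{(I)}\ \ \lambda^{1/2}\leq\eps\leq\lambda^\eta;\qquad
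\text{(II)}\ \ \lambda^{\eta_p}\leq\eps\leq\lambda^{1/2};\qquad
\text{(III)}\ \ p=2,\ \eps\leq\lambda^{1/2+2\sigma}.
\]
Here $0<2\sigma\leq\eta_2-1/2$ will be small. We require $p(2\eta_p-1)\leq1/4$ from the start, and move $\eta_p$ closer to $1/2$ twice below.

\subsection{Wick and Poisson fluctuations}

Put $V_j=\sum_k\kappa_{jk}\int\wick{|u|^{2k}}\dd x$, so that $\sum_jc_jV_j=\cD$.

\begin{lemma}\label{lem:Wick}
For $q\geq2$ and all $\eps\leq1$, $\|U_j[u_\lambda]-V_j\|_{L^q(\mu_0)}\leq Cq^j\ell^j(\eps+\sqrt\lambda)^{1/2}$.
\end{lemma}

\begin{proof}
By Wick's theorem, $U_j[u_\lambda]$ is a sum over $k\leq j$ of superpositions of
\[
\int\wick{\prod_{i=1}^k\bar u_\lambda(x+y_i)\,u_\lambda(x+y_i')}\dd x,\qquad|y_i|,|y_i'|\leq\eps .
\]
The superposing measure has total mass $\kappa_{jk}$ and total variation at most $C\ell^{j-k}$. In Fourier variables, the integrand differs from that of $\int\wick{|u|^{2k}}$ by a factor $1+O(\min\{1,(\eps+\sqrt\lambda)\max_i|n_i|+\lambda\})$. The sum of $(1+\max_i|n_i|)\prod_{i\leq2k}h(n_i)^{-1}$ over $n_1+\dots+n_k=n_{k+1}+\dots+n_{2k}$ converges. This gives the case $q=2$, and hypercontractivity gives the rest.
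\end{proof}

In the state $\xi_u$, the particle positions form a Poisson process with intensity $|u_\lambda|^2/\lambda$. Let $\mathbb P$ be the joint law of $u\sim\mu_0$ and this process. We regard multiplication operators as random variables under $\mathbb P$.

\begin{lemma}\label{lem:Poisson}
Let $\vartheta=\eta/4$ in regime (I) and $\vartheta=1/8$ in regime (II). If $\mathcal Y$ is a linear combination of boundedly many differences $\bU_j-V_j$, with coefficients $O(\ell^p)$, then
\[
\mathbb P(|\mathcal Y|>\lambda^\vartheta)\leq\exp(-\lambda^{-c\vartheta}),
\]
where $c>0$ depends only on $p$. The differences may use different potentials, and different ranges within the same regime.
\end{lemma}

\begin{proof}
Let $A=\|u_\lambda\|_{L^\infty}^2$. A dyadic decomposition gives $\|A\|_{L^q}\leq(q\ell)^C$. Condition on $u$, so that $\bU_j$ has mean $U_j[u_\lambda]$. Write $\bU_j=\sum_\Delta Y_\Delta$ according to the position of the first particle of each tuple. A Poisson variable of mean $m$ has $L^q$-norm at most $C(q+m)$, so $\|Y_\Delta\|_{L^q}\leq C\eps^2(q\lambda/\eps^2+A)^j$. The $O(\eps^{-2})$ variables $Y_\Delta$ split into boundedly many independent families. The Marcinkiewicz--Zygmund inequality yields
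\[
\|\bU_j-U_j[u_\lambda]\|_{L^q(\mathbb P)}\leq(q\ell)^C\,\eps\,(1+\lambda/\eps^2)^j .
\]
With Lemma~\ref{lem:Wick}, $\|\mathcal Y\|_{L^q}\leq(q\ell)^C\lambda^{2\vartheta}$. Apply Markov's inequality with $q=\lambda^{-\vartheta/(2C)}$.
\end{proof}

\subsection{Relative free-energy lower bound}

\begin{proposition}\label{prop:lower}
We have $Z_\lambda/Z_0\leq z+C\lambda^{\vartheta}$, where $\vartheta$ is as above in regimes (I) and (II), and $\vartheta=\sigma/2$ in regime (III).
\end{proposition}

\begin{proof}
\emph{Regimes (I) and (II).} By the Golden--Thompson inequality, \eqref{eq:free}, \eqref{eq:stab} and Lemma~\ref{lem:Poisson},
\begin{equation}\label{eq:GT}
Z_\lambda/Z_0\leq\mathbb E\,e^{-\bW_\lambda}\leq e^{\lambda^\vartheta}z+\exp(\Lambda-\lambda^{-c\vartheta}).
\end{equation}
In regime (I), $\Lambda\leq C\ell^p$. In regime (II), $\Lambda\leq C\ell^p\lambda^{-p(2\eta_p-1)}$, and we take $\eta_p$ so close to $1/2$ that $\Lambda\ll\lambda^{-c/8}$.

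\emph{Regime (III).} We replace the potential by a softer one. Write $v^\eps(x)=v_2^\eps(x,0)$ and set
\[
\theta=\lambda^\sigma,\qquad s=\lambda^{1/2+\sigma},\qquad r=\lambda^{1/2+2\sigma},\qquad n_*=\lambda^{-\eta/2},\qquad\sigma<\eta/4 .
\]
Choose $\varrho\in C_c^\infty(B(0,1))$ with $|1-\hat\varrho(n)|\leq C|n|^m$ and $m\geq1/\sigma$. For $\psi\in H^1(\bT^2)$ put $\psi_<=s^{-2}\varrho(\cdot/s)*\psi$ and $\psi_>=\psi-\psi_<$.

Fix $y\in\bT^2$ and let $\langle\psi\rangle_\eps=\int v^\eps(x-y)\psi(x)\dd x$. For $\psi_>$ we use Poincar\'e's inequality on $B(y,\eps)$ and on $B(y,r)$. The averages of $\psi_>$ over these discs differ by at most $C(\log(1/\eps))^{1/2}\|\nabla\psi_>\|_{L^2(B(y,r))}$. For $\psi_<$ we use $|\nabla\psi_<|^2\leq Cs^{-4}\int_{B(y,2s)}|\psi|^2$ on $B(y,r)$. Since $r/s=\theta$, this gives
\[
\int v^r(x-y)\,|\psi-\langle\psi\rangle_\eps|^2\dd x\leq C\log(1/\eps)\int_{B(y,r)}|\nabla\psi_>|^2+C\theta^2s^{-2}\int_{B(y,2s)}|\psi|^2 .
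\]
Now use $|\langle\psi\rangle_\eps|^2\leq\int v^\eps(x-y)|\psi|^2$ and $(1-\theta)|A+B|^2\leq|A|^2+\theta^{-1}|B|^2$. We get
\begin{equation}\label{eq:Dyson}
\int v^\eps(x-y)|\psi|^2\geq\int w(x-y)|\psi|^2-\frac{C\log(1/\eps)}\theta\int_{B(y,r)}|\nabla\psi_>|^2,
\end{equation}
where $w=(1-\theta)v^r-C\theta s^{-2}\mathbf 1_{B(0,2s)}$.

For the rest of the proof the squares $\Delta$ have side comparable to $r$. For $i\neq j$ let $\alpha_{ij}=\min\{1,n_*/n\}$, where $n$ counts the particles other than $i$ in the square containing $x_j$. This weight does not depend on $x_i$. Since $v^\eps\geq0$, we may insert $\alpha_{ij}$ into $\bU_2$ for a lower bound, and apply \eqref{eq:Dyson} in the variable $x_i$ with $y=x_j$. The discs $B(x_j,r)$ have weighted overlap at most $Cn_*$, and $\lambda n_*\theta^{-1}\log(1/\eps)=o(\theta)$ by Assumption~\ref{ass}. Fix $\gamma>0$ so small that $h'(n)=h(n)-\gamma|n|^2|1-\hat\varrho(sn)|^2\geq h(n)/2$. Then
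\begin{gather*}
\bH_\lambda\geq(1-\theta)\lambda\dG(h)+\theta\lambda\dG(h')+\bW',\\
\bW'=\beta_2\lambda^2\sum_{i\neq j}\alpha_{ij}\,w(x_i-x_j)+c_1\lambda\cN+c_0|\bT^2|.
\end{gather*}
We have
\[
\log\frac{\tr e^{-\lambda\dG(h')}}{Z_0}\leq C\sum_n\frac{\lambda|n|^2(s|n|)^{2m}}{e^{\lambda h(n)/2}-1}\leq C\lambda^{2\sigma m-1}\leq C .
\]
Convexity of $A\mapsto\log\tr e^{-A}$ and the Golden--Thompson inequality therefore give
\begin{equation}\label{eq:convex}
Z_\lambda/Z_0\leq e^{C\theta}\big(\mathbb E\,e^{-\bW'/(1-\theta)}\big)^{1-\theta}.
\end{equation}

To bound $\bW'$ from below, put $n^*_\Delta=\min\{n_\Delta,n_*\}$. The repulsive part of $w$ contributes at least $c\lambda^2r^{-2}\sum_\Delta(n_\Delta-1)n^*_\Delta$. For the attractive part we use $n_\Delta n^*_{\Delta'}+n_{\Delta'}n_\Delta^*\leq n_\Delta n^*_\Delta+n_{\Delta'}n^*_{\Delta'}$. Each square has $O(s^2/r^2)$ others within distance $2s$, so this part costs at most $C\theta\lambda^2r^{-2}\sum_\Delta n_\Delta n_\Delta^*$. Also $|c_1|\leq C\ell\leq\lambda/r^2$. The total contribution of a square is thus nonnegative once $n_\Delta$ exceeds a constant. Hence $\bW'\geq-C\lambda^2r^{-4}=-C\lambda^{-8\sigma}$.

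Under $\mathbb P$, $\|n_\Delta\|_{L^q}\leq(q\ell)^C$. So all $\alpha_{ij}$ equal $1$ outside an event of probability $\exp(-\lambda^{-c\eta})$. When they do, $\bW'/(1-\theta)$ is a combination of interactions with ranges $r$ and $2s$, both in regime (II). By Lemma~\ref{lem:Poisson}, it is within $\lambda^{1/8}$ of $\int\wick{\widetilde P(|u|^2)}$ for a quadratic polynomial $\widetilde P$, outside an event of probability $\exp(-\lambda^{-c/8})$.

The bound on $\nabla G_\lambda$ shows that changing the range from $\eps$ to $r$ changes each $\kappa_{2k}$ by $O(\ell r/\sqrt\lambda)$. So the coefficients of $\widetilde P-P$ are $O(\theta\ell^2)$. By \eqref{eq:Nelson}, the partition function of $\widetilde P$ is $z+O(\theta\ell^2)$. Finally choose $\sigma$ so small that $8\sigma<\min\{c\eta,c/8\}$ and $\sigma<1/8$. We conclude from \eqref{eq:convex} as in \eqref{eq:GT}.
\end{proof}

\subsection{State convergence}

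Return to squares of side comparable to $\eps$, and put $Y=1+\eps^2\sum_\Delta\nu_\Delta^{p-1}$. For $p=2$ this is $1+\lambda\cN$.

\begin{proposition}\label{prop:state}
With $\delta=\vartheta/3$,
\[
|Z_\lambda/Z_0-z|+\|\Gamma_\lambda-Q_\lambda(1)\|_{\gS^1}\leq\lambda^\delta,\qquad\langle e^{\lambda\cN}\rangle\leq\lambda^{-C}.
\]
Moreover, $Y^{p/(p-1)}$ has expectation at most $\lambda^{-\delta/(8p)}$ in both $\Gamma_\lambda$ and $Q_\lambda(1)$.
\end{proposition}

\begin{proof}
Let $\cH$ denote relative entropy. It does not increase when two probability measures are mapped to the corresponding mixtures of pure states \cite[Lemma~B.1]{Lia1}. So \eqref{eq:free} gives $\cH(Q_\lambda(1),\Gamma_0)\leq-\log z-\int\cD\dd\mu$. By Lemma~\ref{lem:Wick},
\[
\tr(\bW_\lambda Q_\lambda(1))=\sum_jc_j\int U_j[u_\lambda]\dd\mu=\int\cD\dd\mu+O(\lambda^\vartheta).
\]
Together with Proposition~\ref{prop:lower}, this yields
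\begin{align*}
0\leq\cH(Q_\lambda(1),\Gamma_\lambda)&=\cH(Q_\lambda(1),\Gamma_0)+\tr(\bW_\lambda Q_\lambda(1))+\log\frac{Z_\lambda}{Z_0}\\
&\leq\log\frac{Z_\lambda}{zZ_0}+C\lambda^\vartheta\leq C\lambda^\vartheta .
\end{align*}
Pinsker's inequality gives the first claim.

Replacing $\beta_1$ by $\beta_1-1$ adds $|\bT^2|G_\lambda(0)-\lambda\cN$ to $\bH_\lambda$. Applying Proposition~\ref{prop:lower} to this polynomial gives $\langle e^{\lambda\cN}\rangle\leq\lambda^{-C}$. Hence $\langle(\lambda\cN)^k\rangle\leq C_k\ell^k$ for every $k$. The same moment bound in $Q_\lambda(1)$ is a Gaussian estimate. This proves the claim about $Y$ for $p=2$.

For $p\geq3$, note that $\langle\bW_\lambda\rangle\leq-\log(Z_\lambda/Z_0)\leq C$, since $\cH(\Gamma_\lambda,\Gamma_0)\geq0$. By \eqref{eq:stab} and H\"older's inequality, $Y^{p/(p-1)}\leq C(\bW_\lambda+\Lambda)$. Its expectation in either state is thus $O(\Lambda)$. This is enough in regime (I). In regime (II), where $\delta=1/24$, it is enough after a last adjustment of $\eta_p$.
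\end{proof}

\subsection{The Fisher information}

\begin{proposition}\label{prop:Fisher}
For every $\phi\in\mathfrak D$,
\[
\lambda^{-2}\big\langle B_\phi^\dagger\bH_\lambda B_\phi+B_\phi\bH_\lambda B_\phi^\dagger-2\bH_\lambda\big\rangle\longrightarrow\int\partial_{\ii\phi}^2\cE\dd\mu .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:Weyl}, the two conjugations replace $\Phi$ by $\Phi\pm\ii\lambda\phi$ in the normal-ordered Hamiltonian. Odd powers of $\lambda\phi$ cancel. The kinetic energy contributes $2\langle\phi,h\phi\rangle$, as required. Both $\Gamma_\lambda$ and $Q_\lambda(1)$ commute with $\cN$, so only number-preserving terms matter. The interaction then contributes boundedly many terms $c_j\lambda^{m-2}\mathbb X$, with $m\geq2$ even and
\[
\mathbb X=\int v_j^\eps(x)\,b(x)\prod_{i\in I}\Phi^\dagger_{x_i}\prod_{i\in I'}\Phi_{x_i}\dd x,\qquad|I|=|I'|\leq p-1,\quad\|b\|_\infty\leq C_\phi .
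\]
The operator $\int v_j^\eps\prod_I\Phi^\dagger_{x_i}\prod_I\Phi_{x_i}$ is a multiplication operator bounded by $CY$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:form}
|\langle\Psi,\mathbb X\Psi'\rangle|\leq C_\phi\|Y^{1/2}\Psi\|\,\|Y^{1/2}\Psi'\| .
\end{equation}
By Proposition~\ref{prop:state}, the terms with $m\geq4$ vanish in the limit.

For $m=2$, let $\chi=\mathbf 1_{\{Y\leq M\}}$ with $M=\lambda^{-\delta/2}$. By \eqref{eq:form}, $\|\chi\mathbb X\chi\|\leq C_\phi M$. Replacing $\mathbb X$ by $\chi\mathbb X\chi$ changes its expectation in either state by at most $C_\phi\lambda^{-\delta/(8p)}M^{-1/(2p-2)}$. Consequently
\[
|c_j|\,\big|\tr\big(\mathbb X(\Gamma_\lambda-Q_\lambda(1))\big)\big|\leq C_\phi\ell^p\big(\lambda^{\delta/2}+\lambda^{\delta/(8p)}\big)\to0 .
\]
In the state $Q_\lambda(1)$, the terms with $m=2$ add up to $\sum_jc_j\int(\partial^2_{\ii\phi}U_j)[u_\lambda]\dd\mu$. The integrand is the second derivative of $u\mapsto\sum_jc_jU_j[m_\lambda u]$ in the direction $\ii m_\lambda^{-1}\phi$, and this direction tends to $\ii\phi$ within a fixed finite-dimensional space. By Lemma~\ref{lem:Wick}, these polynomials of degree at most $2p$ converge to $\cD$ in $L^2(\mu_0)$. Directional derivatives are bounded operators on a finite sum of Wiener chaoses, so the limit is $\int\partial_{\ii\phi}^2\cD\dd\mu$.
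\end{proof}

\section{Quantum-to-classical convergence of the dynamics}\label{sec:dynamics}

Define $\Op$ on $\cT$ by linearity from $\Op(E_\phi)=B_\phi$. Since $\langle\xi_u,B_\phi\xi_u\rangle=E_\phi(u_\lambda)e^{-\lambda\|\phi\|^2/2}$, we have $\|(B_\phi-E_\phi(u))\xi_u\|\to0$ for every $u$. Dominated convergence and Proposition~\ref{prop:state} give, for $F\in\cT$ and $f\in L^1(\mu)$,
\begin{equation}\label{eq:symbol}
\|\Op(F)Q_\lambda(f)-Q_\lambda(Ff)\|_{\gS^1}\to0,\qquad\|\Op(F)\Gamma_\lambda-Q_\lambda(F)\|_{\gS^1}\to0 .
\end{equation}

Work in an eigenbasis of $\bH_\lambda$, with eigenvalues $\mathsf E_n$ and weights $\pi_n=e^{-\mathsf E_n}/Z_\lambda$. The Duhamel inner product of two matrices is
\[
(A,B)_\lambda=\sum_{m,n}w_{mn}\overline{A_{mn}}B_{mn},\qquad w_{mn}=\frac{\pi_n-\pi_m}{\mathsf E_m-\mathsf E_n},
\]
with $w_{mn}=\pi_n$ if $\mathsf E_m=\mathsf E_n$. Since $w_{mn}$ lies between $\pi_m$ and $\pi_n$, bounded operators have finite norm $\|A\|_\lambda$. The evolution $A\mapsto A(t)$ is a unitary group for this inner product, with generator $(\mathbb L_\lambda A)_{mn}=\ii\lambda^{-1}(\mathsf E_m-\mathsf E_n)A_{mn}$. For bounded $A$, the definitions give
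\begin{gather}
\|\mathbb L_\lambda B_\phi\|_\lambda^2=\lambda^{-2}\big\langle B_\phi^\dagger\bH_\lambda B_\phi+B_\phi\bH_\lambda B_\phi^\dagger-2\bH_\lambda\big\rangle,\label{eq:D1}\\
(A,\mathbb L_\lambda B_\phi)_\lambda=\ii\lambda^{-1}\langle[A^\dagger,B_\phi]\rangle .\label{eq:D2}
\end{gather}
Moreover $|w_{mn}-\pi_n|\leq w_{mn}|\mathsf E_m-\mathsf E_n|$, so for bounded $A$ and $B$
\begin{equation}\label{eq:D3}
|(A,B)_\lambda-\langle A^\dagger B\rangle|\leq\lambda\,\|A\|_\lambda\|\mathbb L_\lambda B\|_\lambda .
\end{equation}

\begin{lemma}[Convergence of the generators]\label{lem:generator}
For $F,G\in\cT$, the norm $\|\mathbb L_\lambda\Op(F)\|_\lambda$ stays bounded, and
\[
\limsup_{\lambda\downarrow0}\|\mathbb L_\lambda\Op(F)-\Op(G)\|_\lambda\leq\|\cL F-G\|_{L^2(\mu)} .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:D1}, Proposition~\ref{prop:Fisher} and \eqref{eq:IBP}, $\|\mathbb L_\lambda B_\phi\|_\lambda\to\|\cL E_\phi\|_{L^2(\mu)}$. This gives the boundedness. Then \eqref{eq:D3} and \eqref{eq:symbol} show that $\|\Op(G)\|_\lambda\to\|G\|_{L^2(\mu)}$. By \eqref{eq:D2}, \eqref{eq:Weyl} and \eqref{eq:IBP},
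\[
(B_{\phi'},\mathbb L_\lambda B_\phi)_\lambda=-\frac2\lambda\sin\big(\lambda\Im\langle\phi',\phi\rangle\big)\langle B_{\phi-\phi'}\rangle\longrightarrow\langle E_{\phi'},\cL E_\phi\rangle_{L^2(\mu)} .
\]
Expanding the square proves the lemma for $F=E_\phi$. For $F=\sum_i\alpha_iE_{\phi_i}$, approximate each $\cL E_{\phi_i}$ by some $G_i\in\cT$ and use the triangle inequality, together with $\|\Op(\sum_i\alpha_iG_i-G)\|_\lambda\to\|\sum_i\alpha_iG_i-G\|_{L^2(\mu)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The limits \eqref{eq:static} are part of Proposition~\ref{prop:state}. Since $Q_\lambda$ is a contraction and $S_t$ preserves $\mu$, it suffices to prove \eqref{eq:main} for $f\in L^2(\mu)$. Take a curve $F_s$ as in \eqref{eq:curve} with $F=f$, and put
\[
A_t=\Op(F_0)(t)-\Op(F_t).
\]
Differentiate $s\mapsto\Op(F_s)(t-s)$ in the Duhamel norm. Unitarity and Lemma~\ref{lem:generator} give
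\[
\sup_{|t|\leq T}\|A_t\|_\lambda\leq\int_{-T}^T\|\mathbb L_\lambda\Op(F_s)-\Op(\partial_sF_s)\|_\lambda\dd s\leq\epsilon+o(1).
\]
All limits here are uniform in $s$ and $t$, because the curve is bounded in a finite-dimensional space. Also $\|\mathbb L_\lambda A_t\|_\lambda$ stays bounded. So \eqref{eq:D3} gives
\[
\|A_t\Gamma_\lambda\|_{\gS^1}\leq\langle A_t^\dagger A_t\rangle^{1/2}\leq\epsilon+o(1).
\]
Since $\Gamma_\lambda$ commutes with $\bH_\lambda$, \eqref{eq:symbol} turns this into
\[
\big\|e^{\ii t\bH_\lambda/\lambda}Q_\lambda(F_0)e^{-\ii t\bH_\lambda/\lambda}-Q_\lambda(F_t)\big\|_{\gS^1}\leq\epsilon+o(1).
\]
By \eqref{eq:curve} and Theorem~\ref{thm:classical}, replacing $F_0$ by $f$ and $F_t$ by $f\circ S_t$ costs at most $2\epsilon$. Let $\epsilon\to0$ and change the sign of $t$.
\end{proof}

\section{Quantum-to-classical convergence of correlation functions}\label{sec:correlations}

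\begin{proof}[Proof of Corollary~\ref{cor:main}]
Applying \eqref{eq:main} twice and \eqref{eq:symbol} once gives
\[
\big\|B_\phi(t)Q_\lambda(f)-Q_\lambda\big((E_\phi\circ S_t)f\big)\big\|_{\gS^1}\to0 .
\]
Iterating and taking the trace proves \eqref{eq:cor1}.

For \eqref{eq:cor2} we may assume $k\geq2$, since both sides vanish for $k=1$. For $M\geq1$ let $X_j^M=M\sin(X_{\phi_j}/M)$, which is a combination of two Weyl operators. We first take $M=\lambda^{-\kappa}$ with $0<\kappa<\delta/k^2$.

The operators $X_j^M$ and $M^2(X_{\phi_j}-X_j^M)$ equal $X_{\phi_j}$ and $X_{\phi_j}^3$, respectively, times bounded averages of Weyl operators. The evolution commutes with $\cN$, and $(1+\lambda\cN)^mB_\phi(1+\lambda\cN)^{-m}$ is bounded uniformly in $\lambda$ and in bounded $\phi$. So replacing every $X_{\phi_j}$ by $X_j^M$ changes the left side of \eqref{eq:cor2} by at most $CM^{-2}\langle(1+\lambda\cN)^{k+2}\rangle$. This tends to zero by Proposition~\ref{prop:state}.

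Conjugation by $B_\phi$ moves each $|\xi_u\rangle\langle\xi_u|$ by $O(\sqrt\lambda\|\phi\|)$ in trace norm. Hence $\|B_\phi\Gamma_\lambda B_\phi^\dagger-\Gamma_\lambda\|_{\gS^1}\leq C\lambda^\delta$. For positive operators, $\|A^{1/k}-B^{1/k}\|_{\gS^k}\leq\|A-B\|_{\gS^1}^{1/k}$ by \cite{BKS}. It follows that $\|[B_\phi,\Gamma_\lambda^{1/k}]\|_{\gS^k}\leq C\lambda^{\delta/k}$, and by H\"older's inequality
\begin{equation}\label{eq:interleave}
\Big\langle\prod_jX_j^M(t_j)\Big\rangle=\tr\prod_j\big(X_j^M(t_j)\Gamma_\lambda^{1/k}\big)+O(M^k\lambda^{\delta/k}).
\end{equation}

For self-adjoint $A$, the Araki--Lieb--Thirring inequality \cite{Ara} gives $\|A\Gamma_\lambda^{1/k}\|_{\gS^k}^k\leq\langle|A|^k\rangle$. Fix $M'\geq1$ and apply this to $X_j^M$, $X_j^{M'}$ and their difference. These operators are bounded by $2M$, so their $k$-th moments can be computed in $Q_\lambda(1)$ with error $O(M^k\lambda^\delta)$. In that state all moments of $X_{\phi_j}$ are bounded, and $|X_j^M-X_j^{M'}|\leq|X_{\phi_j}|^3/M'^2$. So replacing $M$ by $M'$ in the trace in \eqref{eq:interleave} costs $C/M'^2+o(1)$.

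Now use \eqref{eq:interleave} with $M'$ in place of $M$, and then \eqref{eq:cor1} with $f=1$ and \eqref{eq:static}. Letting $M'\to\infty$ gives \eqref{eq:cor2}.
\end{proof}

\appendix
\section{Gaussian estimates}

The next bound is a form of the random tensor estimate of \cite{DNY2}. Its derivation from the noncommutative Khintchine inequality is known; see \cite{HP,BLNH}.

\begin{lemma}\label{lem:chaos}
Let $A_n$, for $n=(n_1,\dots,n_m)$ with $|n_j|\leq K$, be matrices with entries $A_n(k,k')$, $|k|,|k'|\leq K$. For $I\subset\{1,\dots,m\}$ let $A_{[I]}$ be the matrix with the same entries, arranged in rows $(k,n_I)$ and columns $(k',n_{I^c})$. Then, for $q\geq\log K\geq2$ and any signs $\iota_j$,
\[
\bigg\|\,\Big\|\sum_nA_n\wick{g_{n_1}^{\iota_1}\cdots g_{n_m}^{\iota_m}}\Big\|\,\bigg\|_{L^q}\leq C_mq^{m/2}\max_I\|A_{[I]}\| .
\]
\end{lemma}

\begin{proof}
Write $g=m^{-1/2}\sum_jg^{(j)}$ with independent copies $g^{(j)}$. The conditional expectation of $\prod_j(g^{(j)}_{n_j})^{\iota_j}$ given $g$ is $m^{-m/2}\wick{\prod_jg_{n_j}^{\iota_j}}$. By Jensen's inequality, it suffices to treat products of independent copies. For independent standard Gaussians, the noncommutative Khintchine inequality states that
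\[
\Big(\mathbb E\Big\|\sum_ig_iA_i\Big\|_{\gS^q}^q\Big)^{1/q}\leq C\sqrt q\,\big(\|\text{row}(A_i)\|_{\gS^q}+\|\text{column}(A_i)\|_{\gS^q}\big),
\]
where the two block matrices place the $A_i$ side by side and one above the other. Apply it once for each copy. Finally $\|A_{[I]}\|_{\gS^q}\leq K^{C_m/q}\|A_{[I]}\|\leq C_m\|A_{[I]}\|$.
\end{proof}

\end{document}
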